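\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Oh}{\mathcal{O}}

\title{The spectral gap of random regular graphs via a single switching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof that the largest absolute value of a nontrivial eigenvalue of a uniform random $d$-regular graph on $n$ vertices is $(2+o(1))\sqrt{d(n-d)/n}$ asymptotically almost surely. One argument covers every $d\le n/2$ that tends to infinity, however slowly. It follows the resolvent at a real point outside the spectrum, and compares it before and after one random switching. No walks or graphs are enumerated, and no form of the semicircle law is assumed.
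\end{abstract}

\section{Introduction}

Let $G_{n,d}$ be chosen uniformly from the simple $d$-regular graphs on $n$ labelled vertices, where $nd$ is even and $d$ may vary with $n$. Write $d=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_n$ for the eigenvalues of its adjacency matrix $A$. The quantity $\lambda=\max(|\lambda_2|,|\lambda_n|)$ governs the expansion of the graph, and we are interested in its typical size. Passing to the complement turns each nontrivial eigenvalue $\lambda_i$ into $-1-\lambda_i$, so it is enough to study $d\le n/2$.

For fixed $d\ge3$, Alon \cite{alon} conjectured and Friedman \cite{friedman} proved that $\lambda\le2\sqrt{d-1}+o(1)$ asymptotically almost surely (a.a.s.). Shorter proofs were later found by Bordenave \cite{bordenave} and, in the permutation model, by Chen, Garza-Vargas, Tropp and van Handel \cite{cgtv}. For growing $d$, Vu \cite{vu} conjectured that a.a.s.
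\[
\lambda=(2+o(1))\sqrt{d(n-d)/n}.
\]
The lower bound follows from the semicircle law of Tran, Vu and Wang \cite{tvw}. The upper bound $\lambda=\Oh(\sqrt d)$ was obtained in successively larger ranges in \cite{bfsu,cgj,ty}.

The sharp constant was reached in three papers. Bauerschmidt, Huang, Knowles and Yau \cite{bhky} treated $n^{\varepsilon}\le d\le n^{2/3-\varepsilon}$, by a high-order expansion of the Green's function built on the local semicircle law of \cite{bky}. Sarid \cite{sarid} stated the result for $1\ll d\le cn$, with $c$ a small constant. For $d\gg\log^{10}n$ his proof combines the trace method, Fourier analysis of conditional edge probabilities, the recursions of Liebenau and Wormald \cite{lw}, and an enumeration of closed walks. For smaller degrees he refers to \cite{bhky}. Finally, He \cite{he} treated $n^{2/3+\varepsilon}\le d\le n/2$, through a local law and a refined analysis at the spectral edge. The papers \cite{bhky,he} also give much finer information than the first-order asymptotics sought here.

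\subsection{Our results}\label{sec:results}

We write $f\ll g$ for $f=o(g)$. (In \cite{bhky} the same symbol means separation by a power of $n$.) We prove the following theorem, which contains the main theorem of \cite{sarid} with $c=1/2$.

\begin{theorem}\label{thm:main}
Let $1\ll d\le n/2$, with $nd$ even. Then a.a.s.\ each of $\lambda_2$ and $-\lambda_n$, and hence also $\lambda$, equals
\[
(2+o(1))\sqrt{d(n-d)/n}.
\]
\end{theorem}

Let $J$ be the all-ones matrix, and put
\[
\bar d=n-1-d,\qquad p=\frac d{n-1},\qquad \sigma^2=\frac{d\bar d}{n-1},\qquad M=A-p(J-I).
\]
For large $n$ we have $\bar d\ge n/3$ and $d/3\le\sigma^2\le d$. The eigenvalues of $M$ are $0$ and $\lambda_2+p,\dots,\lambda_n+p$, and $\Tr M^2=n\sigma^2$. Choose a sign, let $H=\pm M/\sigma$, and let $\mu$ be the largest eigenvalue of $H$. Thus $0\le\mu\le\|H\|\le\sqrt n$. Since $p\ll\sigma$ and $\sigma^2=(1+o(1))d(n-d)/n$, Theorem~\ref{thm:main} is a consequence of the next statement.

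\begin{theorem}\label{thm:mu}
Let $1\ll d\le n/2$, with $nd$ even. For either sign and any fixed $\varepsilon>0$,
\[
\Prob[\,|\mu-2|\ge\varepsilon\,]=\Oh_\varepsilon(n^{-1/2}\log n).
\]
\end{theorem}

The proof studies the resolvent
\[
R_t=(I-tH)^{-1}
\]
as $t$ increases from $0$. It starts at the identity, stays positive definite while $t\mu<1$, and blows up at $t=1/\mu$. We must show that the blow-up happens near $t=1/2$. Before that time we expect $R_t$ to be entrywise close to $m(t)I$, where
\[
m(t)=\frac2{1+\sqrt{1-4t^2}}\qquad\text{solves}\qquad m=1+t^2m^2 .
\]
There are two steps.
\begin{enumerate}
\item With very high probability, $R_t$ is entrywise close to $m(t)I$ for as long as $\|R_t\|\le n^{3/4}$. The difficulty is that $d$ may grow very slowly, so a gain of $1/\sqrt d$ cannot pay for a union bound. We gain a power of $n$ instead, by using the graph left when the two switched edges are deleted. That graph is the same before and after the switching.
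\item An eigenvalue with a flat eigenvector can make $\|R_t\|$ large while hardly moving any entry, so the first step does not exclude it. However, once the entries are controlled, a random switching decreases $\Tr R_t^2$ on average whenever $\Tr R_t^3$ is much larger than $n$. Switchings preserve the uniform distribution, so this situation must be rare.
\end{enumerate}

Several ingredients come from earlier work. Switchings go back to McKay \cite{mckay}. Their use to derive self-consistent equations for the resolvent, together with a continuity argument in the spectral parameter, is the method of \cite{bky,bhky,he}, which are the closest predecessors of our first step. Comparing two graphs through the part they share is in the spirit of the local resampling of \cite{bhy}. Concentration by exchangeable pairs is due to Chatterjee \cite{chatterjee}, and was applied to regular digraphs by Cook \cite{cook1}. The invariance behind our choice of random switching also underlies Cook's shuffling coupling \cite{cook2}. Traces of resolvent powers serve as barriers for the spectrum in \cite{bss,sv,bbh}. What we add is a way of combining these ideas in which no expansion goes past second order and all degrees are handled together. No result from these papers is used in the proof.

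Section~\ref{sec:prelim} contains two facts about resolvents and the properties of the random switching. Section~\ref{sec:entries} carries out the first step. Section~\ref{sec:growth} carries out the second and proves Theorem~\ref{thm:mu}.

\section{Preliminaries}\label{sec:prelim}

Fix $t_*\in(0,1/2)$ and put $\gamma=1-4t_*^2>0$. Then fix $\delta\in(0,1/4]$, sufficiently small in terms of $t_*$. Constants $C$ and $\Oh(\cdot)$ depend only on $t_*$, while $C_\delta$ may also depend on $\delta$. We take $n$, and with it $d$, sufficiently large in terms of $t_*$ and $\delta$. We write $n^{-\omega(1)}$ for a quantity smaller than every fixed power of $1/n$.

Always $0\le t\le t_*$, and all estimates are uniform in $t$. On this interval $m$ is Lipschitz, and
\begin{equation}\label{eq:gamma}
1\le m\le2,\qquad 1-2t^2m\ge\gamma .
\end{equation}
Put $\tau=\pm t/\sigma$, so that $tH=\tau M$, $\tau^2\sigma^2=t^2$ and $\tau=o(1)$. When $t\mu<1$, define
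\[
D_t=R_t-m(t)I,\qquad \Lambda_t=\max_{i,j}|(D_t)_{ij}|,\qquad \Phi_t=\Tr R_t^2 ,
\]
and note that $\|R_t\|=(1-t\mu)^{-1}$ is nondecreasing in $t$. When $t\mu\ge1$, we set $\|R_t\|=\Lambda_t=\Phi_t=\infty$. The subscript $t$ is dropped when $t$ is fixed. The standard basis vectors are $\be_i$, and $\preceq$ is the positive semidefinite order.

\subsection{Bounds on Resolvents}

The first lemma says that a resolvent with bounded entries is stable under a change of a few edges, even if its norm is large.

\begin{lemma}\label{lem:perturb}
Let $R$ be positive definite with entries in $[-3,3]$, and let $|\tau|\le1/100$. Let $W$ be symmetric with at most eight nonzero entries, each equal to $\pm1$. Then $R^{-1}-\tau W$ is positive definite. Its inverse $\tilde R$ has entries in $[-4,4]$ and norm $(1+\Oh(|\tau|))\|R\|$, and entrywise
\[
\tilde R=R+\Oh(|\tau|),\qquad \tilde R=R+\tau RWR+\Oh(\tau^2).
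\]
\end{lemma}

\begin{proof}
Each matrix $R^{1/2}\be_a\be_b^TR^{1/2}$ has norm $\sqrt{R_{aa}R_{bb}}\le3$, so $\|R^{1/2}WR^{1/2}\|\le24$. Hence $R^{-1}-\tau W$ is positive definite and
\[
(1+24|\tau|)^{-1}R\preceq\tilde R\preceq(1-24|\tau|)^{-1}R .
\]
This gives the norm estimate. It also bounds the diagonal entries of $\tilde R$ by $4$, and therefore all its entries. The two expansions follow by using the resolvent identity $\tilde R=R+\tau RW\tilde R$ once and twice.
\end{proof}

The second lemma uses the entries at two nearby times to show that large eigenvalues of $R_t$ carry little weight at each vertex.

\begin{lemma}\label{lem:twotimes}
If $\Lambda_t\le\delta$ and $\Lambda_{(1-\delta)t}\le\delta$, then $R=R_t$ satisfies, for every vertex $i$,
\[
\big((R^2)_{ii}\big)^2\le C\delta\,(R^3)_{ii}+C_\delta .
\]
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the average over the eigenvalues $r>0$ of $R$, each weighted by the square of the $i$th coordinate of its unit eigenvector. Thus $\langle r^k\rangle=(R^k)_{ii}$. The eigenvalue of $R_{(1-\delta)t}$ corresponding to $r$ is $\tilde r=r/(1-\delta+\delta r)$. We always have $\tilde r\le r+\delta$, and for $r\ge2/\delta$ we have $\tilde r\le1/\delta\le r/2$. Therefore
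\[
\langle r\ind_{r\ge2/\delta}\rangle\le2\langle r-\tilde r+\delta\rangle\le2\big(m(t)-m((1-\delta)t)+3\delta\big)\le C\delta .
\]
By Cauchy--Schwarz, $\langle r^2\rangle\le4\delta^{-2}+(C\delta\langle r^3\rangle)^{1/2}$. Squaring gives the claim.
\end{proof}

\subsection{Properties of Random Regular Graphs}

Let $G$ be $d$-regular. Write $N(i)$ for the neighborhood of $i$, and $N[i]=N(i)\cup\{i\}$. For $i\ne j$ put
\[
S(i,j)=N(i)\setminus N[j],\qquad c_{ij}=|S(i,j)|=d-|N(i)\cap N(j)|-A_{ij}.
\]
Then $c_{ij}=c_{ji}\le d$. Each of the $d$ neighbors of $i$ lies in $S(i,j)$ for exactly $\bar d$ vertices $j$, so
\begin{equation}\label{eq:mean}
\sum_{j\ne i}c_{ij}=d\bar d=(n-1)\sigma^2 .
\end{equation}

The \emph{random switching at a vertex $x$} is defined as follows. Choose $y\in N(x)$ and $w\notin N[x]$ uniformly and independently. Then choose $z\in S(w,y)$ uniformly. This set is nonempty, because it has the same size as $S(y,w)$, which contains $x$. The four vertices are distinct, $xy$ and $zw$ are edges, and $xw$ and $zy$ are not. Let $G'$ be the $d$-regular graph obtained by replacing the edges $xy,zw$ by $xw,zy$. A prime marks any quantity evaluated at $G'$. We write $\E_G$ for the expectation over the switching with $G$ held fixed, whereas $\E$ and $\Prob$ also include the choice of $G=G_{n,d}$.

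\begin{lemma}\label{lem:switch}
The random switching has the following properties.
\begin{enumerate}
\item[(a)] For fixed $x$ and $G=G_{n,d}$, the tuples $(G,y,z,w)$ and $(G',w,z,y)$ have the same distribution.
\item[(b)] For fixed $G$ and $x$, and every $f\in\mathbb R^n$, we have $(Mf)_x=\sigma^2\,\E_G[f_y-f_w]$.
\item[(c)] For fixed $G$ and uniformly random $x$, the tuples $(x,y,z,w)$ and $(z,w,x,y)$ have the same distribution, and each of the four vertices is uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $G$ and $x$, each possible triple $(y,z,w)$ has probability $1/(d\bar d\,c_{yw})$. The switching replaces $x$ by $z$ in $S(y,w)$, so $c'_{yw}=c_{yw}$. Thus $(G,y,z,w)\mapsto(G',w,z,y)$ is an involution of the possible outcomes that preserves their probabilities, which is (a). Part (b) is the identity $A/d-(J-I-A)/\bar d=M/\sigma^2$. For (c), the map $(x,y,z,w)\mapsto(z,w,x,y)$ preserves both the set of possible quadruples and $c_{yw}$. The vertices $x,y$ are uniform by regularity, hence so are $z,w$.
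\end{proof}

Call $G$ \emph{typical} if $c_{ij}\ge(1-\delta)\sigma^2$ for all $i\ne j$. This is an upper bound on codegrees. Such bounds are standard (see \cite{ksvw,cook1}), and we include a proof that is valid for all growing $d$.

\begin{lemma}\label{lem:typical}
The graph $G_{n,d}$ is typical with probability $1-n^{-\omega(1)}$.
\end{lemma}

\begin{proof}
Fix $x\ne j$, write $c=c_{xj}$, and switch at $x$. Let $k\ge0$ be an integer with $k+1\le(1-\delta/2)\sigma^2$, and suppose that $c=k$. There are at least $(d-k-1)(\bar d-k-1)$ choices of $(y,w)$ with $y\in N(j)$ and $w\notin N[j]$. For each of them $j\notin\{y,z,w\}$, and after the switching we have $c'=k+1$, $w\in S'(x,j)$ and $y\in S'(j,x)$. By Lemma~\ref{lem:switch}(a),
\[
\Prob[c=k]\,\frac{(d-k-1)(\bar d-k-1)}{d\bar d}
\le\Prob[c=k+1,\ y\in S(x,j),\ w\in S(j,x)]
=\Prob[c=k+1]\,\frac{(k+1)^2}{d\bar d}.
\]
Now $(d-\sigma^2)(\bar d-\sigma^2)=\sigma^4$. Also $d-k-1\ge\delta\sigma^2/2$ and $\bar d-k-1\ge\bar d^2/(n-1)\ge n/9$. It follows that
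\[
\Prob[c=k]\le q\,\Prob[c=k+1],\qquad q=\min\Big(1-\frac\delta2,\ \frac{18d}{\delta n}\Big).
\]
Iterating gives $\Prob[c<(1-\delta)\sigma^2]\le nq^{\delta\sigma^2/2-1}$. This is $n^{-\omega(1)}$, by the first term of the minimum when $d\ge\sqrt n$ and by the second when $d<\sqrt n$. A union bound over $x,j$ completes the proof.
\end{proof}

In a typical graph, the vertices of a switching are well spread.

\begin{lemma}\label{lem:spread}
Let $G$ be typical.
\begin{enumerate}
\item[(a)] Given $x$ and $y$, each of $z,w$ takes any particular value with probability at most $C/n$.
\item[(b)] Let $x$ be uniform, $\bu=\be_x-\be_z$ and $\bv=\be_w-\be_y$. For every $X\succeq0$ that does not depend on the switching, both $\E_G[\bu^TX\bu]$ and $\E_G[\bv^TX\bv]$ are at most $(2+C\delta)\Tr X/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The vertex $w$ is uniform among $\bar d$ choices. The event $z=i$ requires $w\in N(i)$, so its probability is at most $d/(\bar d(1-\delta)\sigma^2)\le C/n$.

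(b) Each quadruple has probability at most $1/((1-\delta)n(n-1)\sigma^4)$. Exactly $c_{ij}^2$ quadruples have $(x,z)=(i,j)$, and the same number have $(y,w)=(i,j)$. So it suffices to bound $\sum_{i\ne j}c_{ij}^2Q_{ij}$, where $Q_{ij}=(\be_i-\be_j)^TX(\be_i-\be_j)$. Since $X\succeq0$, we have $0\le Q_{ij}\le2X_{ii}+2X_{jj}$ and $\sum_{i,j}Q_{ij}\le2n\Tr X$. By \eqref{eq:mean} and typicality, for each $i$,
\[
\sum_{j\ne i}(c_{ij}^2-\sigma^4)_+\le2d\sum_{j\ne i}(c_{ij}-\sigma^2)_+=2d\sum_{j\ne i}(\sigma^2-c_{ij})_+\le6\delta n\sigma^4 .
\]
Hence $\sum_{i\ne j}c_{ij}^2Q_{ij}\le(2+24\delta)n\sigma^4\Tr X$, and the claim follows.
\end{proof}

\section{Entries of the Resolvent}\label{sec:entries}

In this section we show that $\Lambda_t$ stays small for as long as $\|R_t\|\le n^{3/4}$. We fix $t$ and two vertices $x,j$, possibly equal, and always switch at $x$. Let $E$ be the adjacency matrix of the two edges $xy,zw$, and define
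\[
R^\circ=(I-\tau(M-E))^{-1},\qquad \phi=R^\circ_{yj}-R^\circ_{wj}.
\]
The map $(G,y,z,w)\mapsto(G',w,z,y)$ leaves $M-E$ unchanged. It therefore leaves $R^\circ$ unchanged and reverses the sign of $\phi$.

\subsection{A Fixed Graph}

We first express $D_{xj}$ through the average of $\phi$.

\begin{lemma}\label{lem:equation}
Suppose that $\Lambda\le2\delta$ and $\|R\|\le2n^{3/4}$. Then $R^\circ$ exists and has entries in $[-4,4]$. If $G$ is also typical, then
\begin{align}
\E_G|R^\circ_{wj}|&\le Cn^{-1/8},\label{eq:cross}\\
\tau\sigma^2\,\E_G\phi&=(1-t^2m)D_{xj}-t^2m\,I_{xj}\,\E_GD_{yy}+\Oh(\delta^2).\label{eq:selfcons}
\end{align}
\end{lemma}

\begin{proof}
The first assertion is Lemma~\ref{lem:perturb} with $W=-E$. Let $\kappa$ and $\kappa^\circ$ be the maxima of $|R_{ab}|$ and $|R^\circ_{ab}|$, respectively, over $a\in\{z,w\}$ and $b\in\{x,y,j\}$. For every vertex $b$ we have
\[
\sum_aR_{ab}^2=(R^2)_{bb}\le\|R\|R_{bb}\le6n^{3/4}.
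\]
Conditioning on $y$ and using Lemma~\ref{lem:spread}(a), we get $\E_G\kappa^2\le Cn^{-1/4}$, and so $\E_G\kappa\le Cn^{-1/8}$. The resolvent identity $R^\circ=R-\tau R^\circ ER$ reads
\[
R^\circ_{ab}=R_{ab}-\tau\big(R^\circ_{ax}R_{yb}+R^\circ_{ay}R_{xb}+R^\circ_{az}R_{wb}+R^\circ_{aw}R_{zb}\big).
\]
Hence $\kappa^\circ\le\kappa+|\tau|(6\kappa^\circ+8\kappa)$. This gives $\kappa^\circ\le2\kappa$, and proves \eqref{eq:cross}.

Next, Lemma~\ref{lem:perturb} gives $R=R^\circ+\tau RER+\Oh(\tau^2)$ entrywise. In
\[
(RER)_{aj}=R_{ax}R_{yj}+R_{ay}R_{xj}+R_{az}R_{wj}+R_{aw}R_{zj},
\]
the last two terms are always $\Oh(\kappa)$, and for $a=w$ so are the first two. Thus
\begin{equation}\label{eq:expand}
R_{yj}-R_{wj}=\phi+\tau\big(R_{yy}R_{xj}+R_{yx}R_{yj}+\Oh(\kappa+|\tau|)\big).
\end{equation}
We have $|R_{yx}R_{yj}|\le4\delta^2$ unless $y=j$, which has probability at most $1/d$. Also, $R-I=\tau MR$, so Lemma~\ref{lem:switch}(b) gives $R_{xj}-I_{xj}=\tau\sigma^2\E_G[R_{yj}-R_{wj}]$. Insert \eqref{eq:expand}, and note that $n^{-1/8}$, $|\tau|$ and $1/d$ are all at most $\delta^2$ for large $n$. We obtain
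\[
R_{xj}-I_{xj}=\tau\sigma^2\,\E_G\phi+t^2R_{xj}\,\E_GR_{yy}+\Oh(\delta^2).
\]
Substituting $R=mI+D$ and $m-1=t^2m^2$ yields \eqref{eq:selfcons}.
\end{proof}

\subsection{A Random Graph}

If $D_{xj}$ is an entry of nearly maximal size and this size is about $\delta$, then \eqref{eq:selfcons} forces $\E_G\phi$ to have a definite sign. Since a switching reverses the sign of $\phi$, this should be unlikely. To measure the distance from such a situation, fix $\theta\in\{-1,1\}$ and define
\[
\rho=\rho(G)=\max\big(\Lambda-\delta,\ \ \delta-\theta D_{xj},\ \ n^{-3/4}\|R\|-1\big),
\]
with $\rho=\infty$ if $t\mu\ge1$. Note that $\rho\ge0$, because $\theta D_{xj}\le\Lambda$.

\begin{proposition}\label{prop:crossing}
For all $t,x,j,\theta$ we have $\Prob[\rho\le\delta^2/100]\le n^{-12}$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:equation} applies whenever $\rho\le\delta$. If $G$ is typical and $\rho\le\delta^2$, then $\theta D_{xj}\ge\delta-\delta^2$ and $|D_{yy}|\le\delta+\delta^2$. So \eqref{eq:selfcons} and \eqref{eq:gamma} give
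\begin{equation}\label{eq:sign}
\theta\tau\sigma^2\,\E_G\phi\ge(1-2t^2m)\delta-C\delta^2\ge\gamma\delta/2 .
\end{equation}
Moreover, Lemma~\ref{lem:perturb}, applied to $G$ or to $G'$ with $W=\pm(A'-A)$, shows that
\begin{equation}\label{eq:lipschitz}
|\rho'-\rho|\le C|\tau|\qquad\text{whenever }\min(\rho,\rho')\le\delta .
\end{equation}

Let $\eta=\delta^2/200$, and put $P_k=\Prob[\rho\le2k\eta]$ for $1\le k\le100$. Fix $k\le99$ and consider the weight
\[
F=\big((2k+1)\eta-\rho\big)_+\in[0,1].
\]
It vanishes unless $\rho\le\delta^2$, and it is at least $\eta$ when $\rho\le2k\eta$. By \eqref{eq:sign}, with Lemma~\ref{lem:typical} and the bound $|\phi|\le8$ taking care of atypical graphs,
\begin{equation}\label{eq:lower}
\theta\tau\sigma^2\,\E[F\phi]\ge\tfrac12\gamma\delta\eta\,P_k-n^{-\omega(1)} .
\end{equation}
Here and below, a product is read as zero when its weight vanishes.

For the opposite bound, recall that $R^\circ$ is unchanged by the map in Lemma~\ref{lem:switch}(a). That lemma therefore gives $\E[FR^\circ_{yj}]=\E[F'R^\circ_{wj}]$, that is,
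\[
\E[F\phi]=\E[(F'-F)R^\circ_{wj}].
\]
By \eqref{eq:lipschitz} we have $|F'-F|\le C|\tau|$. Since $C|\tau|\le\eta$ for large $n$, we also have $F=F'=0$ unless $\rho\le(2k+2)\eta$. Using \eqref{eq:cross}, Lemma~\ref{lem:typical} and $\tau^2\sigma^2\le1$, we find
\begin{equation}\label{eq:upper}
\big|\tau\sigma^2\,\E[F\phi]\big|\le C\,\E\big[\,|R^\circ_{wj}|\,\ind_{\rho\le(2k+2)\eta}\big]\le Cn^{-1/8}P_{k+1}+n^{-\omega(1)} .
\end{equation}
Together, \eqref{eq:lower} and \eqref{eq:upper} give $P_k\le C_\delta n^{-1/8}P_{k+1}+n^{-\omega(1)}$. Applying this for $k=1,\dots,99$ yields $P_1\le C_\delta n^{-99/8}\le n^{-12}$.
\end{proof}

\begin{corollary}\label{cor:entries}
With probability at least $1-2n^{-7}$, we have $\Lambda_t\le\delta$ for every $t\in[0,t_*]$ such that $\|R_t\|\le n^{3/4}$.
\end{corollary}

\begin{proof}
Suppose that the conclusion fails. Since $\Lambda_0=0$ and $\|R_t\|$ is nondecreasing, continuity provides $T\le t_*$ with $\Lambda_T=\delta$ and $\|R_T\|\le n^{3/4}$. Choose $x,j,\theta$ with $\theta(D_T)_{xj}=\delta$. On $[0,T]$, the derivative $\frac{\mathrm d}{\mathrm dt}R_t=HR_t^2$ has norm at most $n^2$. So rounding $T$ down to a multiple $t$ of $n^{-3}$ changes each entry of $D$ by $\Oh(1/n)$, and does not increase $\|R\|$. At this $t$ we have $\rho\le\delta^2/100$. There are at most $2n^5$ choices of $(t,x,j,\theta)$, and Proposition~\ref{prop:crossing} applies to each.
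\end{proof}

\section{Growth of the Resolvent}\label{sec:growth}

It remains to show that $\Phi_t=\Tr R_t^2$ is unlikely to reach $n^{3/2}$. From now on the vertex $x$ of the switching is uniformly random. We begin with the average effect of one switching on $\Phi$.

\begin{lemma}\label{lem:drift}
If $G$ is typical, $\Lambda_t\le\delta$ and $\Lambda_{(1-\delta)t}\le\delta$, then at time $t$,
\[
\frac{n\sigma^2}8\,\E_G[\Phi'-\Phi]\le-\frac\gamma2\Tr R^3+C_\delta n .
\]
\end{lemma}

\begin{proof}
With $\bu=\be_x-\be_z$ and $\bv=\be_w-\be_y$, the switching adds $W=\bu\bv^T+\bv\bu^T$ to $M$. By Lemma~\ref{lem:perturb}, $R'$ is positive definite and $\Lambda'\le2\delta$. Two uses of the resolvent identity give
\[
R'-R=\tau R\,(W+\tau WR'W)\,R .
\]
The four vertices are distinct, so $\bu^TR'\bu$ and $\bv^TR'\bv$ equal $2m+\Oh(\delta)$, while $\bu^TR'\bv=\Oh(\delta)$. As $\pm W\preceq\bu\bu^T+\bv\bv^T$, it follows that
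\[
WR'W=(\bv^TR'\bv)\,\bu\bu^T+(\bu^TR'\bu)\,\bv\bv^T+(\bu^TR'\bv)\,W\preceq(2m+C\delta)(\bu\bu^T+\bv\bv^T).
\]
The matrix $W+\tau WR'W$ has bounded entries and is supported on the four vertices. Hence the Hilbert--Schmidt norm of $R'-R$ is at most $C|\tau|\sum_{a\in\{x,y,z,w\}}\|R\be_a\|^2$. From $\Phi'-\Phi=2\Tr[R(R'-R)]+\Tr[(R'-R)^2]$ we now obtain
\begin{equation}\label{eq:threeterms}
\Phi'-\Phi\le4\tau\,\bu^TR^3\bv+(4m+C\delta)\tau^2\big(\bu^TR^3\bu+\bv^TR^3\bv\big)+C\tau^2\!\!\sum_{a\in\{x,y,z,w\}}\!\!\big((R^2)_{aa}\big)^2 .
\end{equation}

We average the three terms in turn. By parts (c) and (b) of Lemma~\ref{lem:switch}, and since $\tau MR=R-I$,
\[
\tau\,\E_G[\bu^TR^3\bv]=-2\tau\,\E_G\big[(R^3)_{xy}-(R^3)_{xw}\big]=-\frac{2\tau}{n\sigma^2}\Tr(MR^3)=-\frac2{n\sigma^2}\big(\Tr R^3-\Tr R^2\big).
\]
By Lemma~\ref{lem:spread}(b), the second term of \eqref{eq:threeterms} has mean at most $(16m+C\delta)\tau^2\Tr R^3/n$. Each of the four vertices is uniform, so by Lemma~\ref{lem:twotimes} the third term has mean at most $\tau^2(C\delta\Tr R^3/n+C_\delta)$. Altogether,
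\[
\frac{n\sigma^2}8\,\E_G[\Phi'-\Phi]\le-(1-2t^2m-C\delta)\Tr R^3+\Tr R^2+C_\delta n .
\]
Finally, $\Tr R^2\le\delta\Tr R^3+\delta^{-2}n$. The lemma follows from \eqref{eq:gamma}, as $\delta$ is small.
\end{proof}

\begin{proposition}\label{prop:third}
For every $t\in[0,t_*]$,
\[
\E\big[\ind_{\Phi_t\le n^{3/2}}\Tr R_t^3\big]\le C_\delta n .
\]
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the event that $G$ is atypical or violates the conclusion of Corollary~\ref{cor:entries}, so that $\Prob[\mathcal B]\le3n^{-7}$. Let $\Omega=\{\Phi\le n^{3/2}\}\setminus\mathcal B$. On $\Omega$ we have $\|R_{(1-\delta)t}\|\le\|R_t\|\le n^{3/4}$, so Lemma~\ref{lem:drift} applies.

Put $\Psi=\min(\Phi,n^{3/2})$. The increment $\Psi'-\Psi$ has mean zero, since $G'$ has the same distribution as $G$. It is at most $\Phi'-\Phi$ on $\Omega$, at most $0$ when $\Phi>n^{3/2}$, and at most $n^{3/2}$ on $\mathcal B$. Therefore
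\[
0=\frac{n\sigma^2}8\,\E[\Psi'-\Psi]\le-\frac\gamma2\,\E[\ind_\Omega\Tr R^3]+C_\delta n+n^{7/2}\,\Prob[\mathcal B],
\]
and $\E[\ind_\Omega\Tr R^3]\le C_\delta n$. On the rest of the event $\{\Phi\le n^{3/2}\}$ we have $\Tr R^3\le n^{9/4}$, so it contributes at most $n^{9/4}\,\Prob[\mathcal B]=o(1)$.
\end{proof}

Integrating over $t$ now gives the upper bound on $\mu$, and Corollary~\ref{cor:entries} gives the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
We may assume $\varepsilon<1$. For the upper bound take $t_*=1/(2+\varepsilon)$, and suppose that $\mu\ge2+\varepsilon$. Since $\|H\|\le\sqrt n$, we have $\Phi_{1/n}\le4n$, whereas $\Phi_t\to\infty$ as $t$ increases to $1/\mu\le t_*$. Moreover,
\[
\frac{\mathrm d}{\mathrm dt}\Phi_t=2\Tr(HR_t^3)=\frac2t\big(\Tr R_t^3-\Tr R_t^2\big)\le\frac2t\Tr R_t^3 .
\]
Integrating from $1/n$ to the first later time at which $\Phi_t=n^{3/2}$, we get
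\[
n^{3/2}-4n\le\int_{1/n}^{t_*}\frac2t\,\ind_{\Phi_t\le n^{3/2}}\Tr R_t^3\,\mathrm dt .
\]
For every graph the integral is nonnegative, and by Proposition~\ref{prop:third} its expectation is $\Oh_\varepsilon(n\log n)$. Markov's inequality gives $\Prob[\mu\ge2+\varepsilon]=\Oh_\varepsilon(n^{-1/2}\log n)$.

For the lower bound, note that the derivative of $m$ tends to infinity as $t$ increases to $1/2$. So we can choose $0<t_0<t_*<1/2$, and then a small $\delta$, all depending only on $\varepsilon$, such that
\[
m(t_*)-m(t_0)>8\varepsilon^{-2}(t_*-t_0)+2\delta .
\]
Suppose that $\mu\le2-\varepsilon$. Then for all $t\le t_*$ we have $\|R_t\|\le2/\varepsilon$, and hence $\frac{\mathrm d}{\mathrm dt}R_t=HR_t^2\preceq8\varepsilon^{-2}I$. It follows that $(R_{t_*})_{11}-(R_{t_0})_{11}\le8\varepsilon^{-2}(t_*-t_0)$, so $\Lambda_{t_0}$ and $\Lambda_{t_*}$ cannot both be at most $\delta$. By Corollary~\ref{cor:entries}, $\Prob[\mu\le2-\varepsilon]\le2n^{-7}$.
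\end{proof}

Applying Theorem~\ref{thm:mu} with both signs gives Theorem~\ref{thm:main}, by the reduction in Section~\ref{sec:results}.

\end{document}
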